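\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Stability at every Reynolds number]{Hypocoercivity and stability of the flow around a rotating cylinder at every Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A circular cylinder spinning in an unbounded viscous fluid drives the steady planar flow $\alpha x^\perp/|x|^2$, where $\alpha$ is the Reynolds number. With the no-slip condition, this flow was known to be asymptotically stable under small perturbations of finite energy only when $|\alpha|$ is small. We prove that it is stable for every $\alpha$. A hypocoercive functional compensates for the failure of Hardy's inequality in the plane, and a weighted energy estimate on a complex contour excludes the growing modes that the wall might create. The same argument shows that Poiseuille flow in a pipe has no growing or neutral axisymmetric mode at any Reynolds number. No numerical computation of spectra is used.
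\end{abstract}

\section{Introduction}

A few laminar flows appear in computations to be linearly stable however small the viscosity is. They include Couette flow between plates, circular Couette flow under planar perturbations, and Poiseuille flow in a pipe \cite{DR,MT}. When the fluid adheres to a wall this is hard to prove. Energy estimates cover small Reynolds numbers, and boundary layer analysis covers very large ones. Neither reaches the range in between, and viscosity can be destabilizing, as it is for plane Poiseuille flow. The model result valid for all Reynolds numbers is Romanov's theorem on plane Couette flow \cite{Romanov}, which builds on Wasow's study of the zeros of the integral of the Airy function \cite{Wasow}.

In this work we prove that the flow outside a rotating cylinder is nonlinearly, asymptotically stable in the plane at every Reynolds number (Theorem \ref{T:cyl}). This removes the smallness assumption on the rotation from a theorem of Maekawa \cite{Maekawa}. We also prove that pipe flow is spectrally stable under axisymmetric perturbations at every Reynolds number (Theorem \ref{T:pipe}).

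The functional in \S\ref{S:hypo} comes from the work of Beck and Wayne \cite{BW} on bar states of the Navier--Stokes equation on the torus. Following Villani \cite{Villani} and Gallagher, Gallay and Nier \cite{GGN}, they add to the energy a cross term built from the commutator of $\partial_x$ with the advection. The advection, which is invisible in the energy identity, then produces a positive potential, and the ground state energy of a Schr\"odinger operator converts that potential into decay. Their purpose was to obtain a fast rate at small viscosity. Here the cross term is used to obtain a weighted estimate at large distances, at all viscosities.

Let $\Omega=\{x\in\mathbb R^2:|x|>1\}$, with polar coordinates $(r,\theta)$, and let $x^\perp=(-x_2,x_1)$. In units in which the viscosity is one, the fluid velocity satisfies
\[
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u|_{\partial\Omega}=\alpha x^\perp ,
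\]
and vanishes at infinity. For each $\alpha\in\mathbb R$ there is a steady solution $\alpha U$, where $U=x^\perp/|x|^2$. Write $u=\alpha U+v$. Since $\curl U=0$, the perturbation solves
\begin{equation}\label{E:pert}
\partial_tv+\cL v+P(v\cdot\nabla v)=0,\qquad \cL v=Av+\alpha P(U^\perp\curl v).
\end{equation}
Here $P$ is the Leray projection onto $L^2_\sigma(\Omega)$, $A$ is the Stokes operator with the no-slip condition, and $D(\cL)=D(A)$. We set $X=H^1_0\cap L^2_\sigma$ and write $\|\cdot\|$ for $L^2$ norms.

Our goal is to show that $e^{-t\cL}$ obeys the same basic estimates as the Stokes semigroup. Two difficulties stand in the way. The first is the wall. The linearized vorticity is a passive scalar, but it has no local boundary condition, and its $L^2$ norm need not decrease. Growing modes correspond to zeros of an integral of a Bessel function of complex order. We rule them out by estimating a primitive of the vorticity, which does vanish at the wall, along a tilted contour.

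The second difficulty is at infinity. The field $U$ decays at the scale-critical rate $1/r$, and the inequality $\|v/r\|\le C\|\nabla v\|$ is false in $\Omega$. Hence the second term in $\cL$ is not a small perturbation of $A$, even for small $\alpha$. A functional of the type used in \cite{BW} shows that the rotation itself supplies a substitute for this inequality.

The closest earlier result is \cite{Maekawa}, where the conclusion of Theorem \ref{T:cyl} is obtained for small $|\alpha|$ from an explicit formula for the resolvent. The reduction to a Bessel integral is also found there. Higaki \cite{Higaki} treats small flows that are close to $\alpha U$, and Guillod \cite{Guillod} uses energy methods for critically decaying flows that carry a flux instead of a circulation. Li, Zhang and Zhang \cite{LZZ} study fast rotation with a Navier-type boundary condition. To our knowledge, the no-slip problem was open for all $\alpha$ outside a small interval. Complex deformation is a classical device, and it was used for spectral bounds in problems without boundaries in \cite{GGN,LWZ}.

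The axisymmetric pipe problem goes back to Sexl \cite{Sexl}. Chen, Wei and Zhang \cite{CWZ} proved linear stability of pipe flow, without any symmetry assumption, at sufficiently large Reynolds number. Herron \cite{Herron} proposed an operator-theoretic argument for the axisymmetric case, and is sometimes credited with that result. We have not been able to compare his argument with ours, so any claim of priority for Theorem \ref{T:pipe} is subject to this reservation. Theorem \ref{T:cyl} is not affected.

In \S\ref{S:modes} we show that $\cL$ has no growing or neutral modes. In \S\ref{S:hypo} we prove a uniform resolvent estimate by hypocoercivity and deduce nonlinear stability. Pipe flow is treated in \S\ref{S:pipe}, and \S\ref{S:disc} lists some questions that remain open.

\section{Anomalous modes at the wall}\label{S:modes}

We call $v\ne0$ an anomalous mode if $(\lambda+\cL)v=0$ for some $\lambda\neq0$ with $\Re\lambda\ge0$. The operator $\cL$ commutes with rotations, so we may assume that $v$ has a single angular frequency $n$. If $n=0$, then $v$ is azimuthal, $U^\perp\cdot v=0$, and the energy identity gives $v=0$. By conjugation we may therefore take $n\ge1$. Then $v=\nabla^\perp(\psi(r)e^{in\theta})$ with $\psi(1)=\psi'(1)=0$. Put
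\[
\beta=\alpha n,\qquad \Delta_n=\partial_r^2+r^{-1}\partial_r-n^2r^{-2},\qquad \cP=\lambda-\Delta_n+i\beta r^{-2}.
\]
The vorticity $\omega=\Delta_n\psi$ is square integrable and solves $\cP\omega=0$. It is therefore a nonzero multiple of $K_\mu(\sqrt\lambda\,r)$, where $\mu=\sqrt{n^2+i\beta}$. Since $\Delta_nr^{-n}=0$, the boundary conditions on $\psi$ imply $\int_1^\infty\omega\, r^{1-n}dr=0$. For $\alpha=0$ there are clearly no anomalous modes, and the next result shows that there are none for any $\alpha$.

\begin{Proposition}\label{P:modes}
Let $n\ge1$, $\beta\in\mathbb R\setminus\{0\}$, $\Re\lambda\ge0$ and $\lambda\ne0$. Then
\[
\int_1^\infty K_\mu(\sqrt\lambda\,r)\,r^{1-n}\,dr\ne0 .
\]
\end{Proposition}

The rest of this section contains the proof. Conjugating if necessary, we take $\beta>0$. Suppose that the integral vanishes. With $\omega=K_\mu(\sqrt\lambda\,r)$, define
\[
W(r)=\int_r^\infty\omega(r')\,r'^{\,1-n}dr',\qquad Z(r)=r^2\int_r^\infty W(r')\,r'^{-3}dr'.
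\]
The equation $\cP\omega=0$ is equivalent to
\[
\big(W_{rr}+(2n-1)W_r/r\big)_r=(\lambda+i\beta r^{-2})W_r .
\]
We integrate from $r$ to $\infty$ and pass to the variable $\zeta=\log r$. This gives
\begin{equation}\label{E:system}
\cD W+\Lambda e^{2\zeta}W+i\beta(W-2Z)=0,\qquad Z_\zeta=2Z-W,\qquad W|_{\zeta=0}=0,
\end{equation}
with $\Lambda=\lambda$ and $\cD=-\partial_\zeta^2-2(n-1)\partial_\zeta$. Pipe flow leads to the same system with another $\cD$, so we arrange the computation to cover both cases. Write $\Lambda=\sigma-i\tau$, where $\sigma\ge0$.

Let $\Gamma$ be a contour $\zeta(s)$, $s\ge0$, that starts at $0$ and has $\zeta_s=e^{i\varphi_1(s)}$. We take $\varphi_1=\varphi$ for $s<s_1$ and $\varphi_1=0$ for $s>s_1$. Thus $\Gamma$ has a tilted leg followed by a horizontal one. We shall measure $W$ by $\int|W(\zeta(s))|^2m(s)\,ds$, with a positive weight $m$. On the tilted leg,
\[
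|W(se^{i\varphi})|^2=|W(s)|^2+2\varphi s\,\Im\big(W\overline{W_\zeta}\big)(s)+O(\varphi^2).
\]
To first order, therefore, tilting adds a cross term of the kind used in \cite{BW}. A finite tilt keeps the higher terms as well.

Fix a phase $\chi\in(\varphi,\pi/2]$, and set
\[
\vartheta=2\Im\zeta,\qquad \delta_1=\chi-\varphi_1,\qquad \delta=\chi-\varphi .
\]
Multiply \eqref{E:system} by $e^{-i\chi}m\overline W$, integrate along $\Gamma$ with respect to $d\zeta$, and take the real part. We obtain
\begin{equation}\label{E:identity}
T_{\rm visc}+\int_0^\infty e^{2\Re\zeta}\big[\sigma\cos(\vartheta-\delta_1)+\tau\sin(\vartheta-\delta_1)\big]|W|^2m\,ds+\beta\,T_{\rm shear}=0,
\end{equation}
where
\[
T_{\rm visc}=\Re\int_\Gamma e^{-i\chi}m\,(\cD W)\overline W\,d\zeta,\qquad
T_{\rm shear}=\Re\int_\Gamma ie^{-i\chi}m\,(W-2Z)\overline W\,d\zeta .
\]
We estimate these two terms separately. Below, $\kappa(s)\ge0$ is constant on each leg and $E(s)=\exp\int_0^s\kappa$. In our applications all integrands decay at least exponentially in $s$.

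\subsection{The shear term}

\begin{Lemma}\label{L:shear}
If $m_s\ge2\kappa m$ and $\kappa\sin\delta_1+\sin\chi\ge1$ on both legs, then $T_{\rm shear}\ge0$. If moreover $\varphi=0$ and $\chi=\pi/2$, then $T_{\rm shear}>0$ unless $W\equiv0$.
\end{Lemma}

\begin{proof}
Since $Z_s=e^{i\varphi_1}(2Z-W)$, adding $\int(m|Z|^2)_s\,ds=-m(0)|Z(0)|^2$ to $T_{\rm shear}$ gives
\[
T_{\rm shear}\ge\int_0^\infty m\Big\{\sin\delta_1|W|^2+2(\kappa+2\cos\varphi_1)|Z|^2-2\Re\big[(ie^{-i\delta_1}+e^{-i\varphi_1})Z\overline W\big]\Big\}ds .
\]
We have $|ie^{-i\delta_1}+e^{-i\varphi_1}|^2=2+2\sin(\delta_1-\varphi_1)$. Hence the quadratic form in braces is nonnegative when
\[
(\kappa+2\cos\varphi_1)\sin\delta_1\ge1+\sin(\delta_1-\varphi_1).
\]
This is our hypothesis, because $2\sin\delta_1\cos\varphi_1-\sin(\delta_1-\varphi_1)=\sin\chi$. If $\varphi=0$ and $\chi=\pi/2$, the form is at least $|W-2Z|^2=|Z_\zeta|^2$. It vanishes identically only if $Z$, and hence $W$, is zero.
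\end{proof}

\subsection{The viscous term}

\begin{Lemma}\label{L:visc}
Let $j\in\{0,2\}$, and suppose that $\Theta=j\vartheta-\chi-\varphi_1$ satisfies $|\Theta|<\pi/2$ on $\Gamma$. Let $u$ be holomorphic near $\Gamma$ with $u(0)=0$, and put $\rho=E|u|$. Then
\[
-\Re\int_\Gamma e^{i(j\vartheta-\chi)}E^2u_{\zeta\zeta}\,\overline u\,d\zeta\ \ge\ \int_0^\infty\Big(\cos\Theta\,\rho_s^2-\frac{\kappa^2}{\cos\Theta}\rho^2\Big)ds-j\sin\varphi\,\sin\Theta(s_1^-)\,\rho(s_1)^2 .
\]
\end{Lemma}

\begin{proof}
Let $\ell=j\sin\varphi_1$, so that $\Theta_s=2\ell$ on each leg. The functions $u_\zeta$ and $e^{ij\vartheta}E^2\overline u$ are continuous at the corner. Integrating by parts, we find that the left side equals
\[
\Re\int_0^\infty e^{i\Theta}E^2\big(|u_s|^2+2(\kappa+i\ell)u_s\overline u\big)\,ds .
\]
Away from the isolated zeros of $u$, write $Eu=\rho e^{i\eta}$ and $p=\eta_s-\ell$. The integrand is then
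\[
\cos\Theta\,\big[\rho_s^2+(p^2-\ell^2-\kappa^2)\rho^2\big]-\sin\Theta\,\big[2\kappa p\rho^2+\ell(\rho^2)_s\big].
\]
Minimizing over $p$, we see that this is at least
\[
\cos\Theta\,\rho_s^2-\Big(\frac{\kappa^2}{\cos\Theta}+\ell^2\cos\Theta\Big)\rho^2-\ell\sin\Theta\,(\rho^2)_s .
\]
Integration by parts in the last term produces the stated corner term and $\int2\ell^2\cos\Theta\,\rho^2ds$. The latter dominates the negative term containing $\ell^2$.
\end{proof}

\subsection{The choice of contour}

For the cylinder we take
\[
u=e^{(n-1)\zeta}W,\qquad m=E^2e^{2(n-1)\Re\zeta}.
\]
Then $m_s\ge2\kappa m$, $m|W|^2=\rho^2$, and
\[
m(\cD W)\overline W=E^2\big(-u_{\zeta\zeta}+(n-1)^2u\big)\overline u .
\]

If $\tau\le0$, we choose $\varphi=0$, $\chi=\pi/2$ and $\kappa=0$. Then $T_{\rm visc}=0$, the middle term in \eqref{E:identity} is nonnegative, and $T_{\rm shear}>0$. This is a contradiction.

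If $\tau>0$, we use the one-parameter family
\begin{equation}\label{E:family}
0<\varphi<\frac\pi6,\qquad \chi=\frac\pi2-2\varphi,\qquad \delta=\frac\pi2-3\varphi,\qquad \kappa=\frac{2\sin^2\varphi}{\sin\delta},\qquad q=\cot\varphi .
\end{equation}
We use this value of $\kappa$ on both legs, and we place the corner at $\vartheta=\delta+\pi/2$. Along $\Gamma$, and between $\Gamma$ and the real axis,
\[
-\frac\pi4\le\arg(\sqrt\lambda\,e^\zeta)\le\frac\pi2-\frac{3\varphi}2 .
\]
Hence $\omega$, $W$ and $Z$ are holomorphic and decay superexponentially there, and \eqref{E:identity} is valid.

Since $\kappa\sin\delta=1-\sin\chi$ and $\sin\delta_1\ge\sin\delta$, Lemma \ref{L:shear} gives $T_{\rm shear}\ge0$. The terms containing $\sigma$ and $(n-1)^2$ are nonnegative, because $|\vartheta-\delta_1|\le\pi/2$ and $\cos\delta_1>0$. In Lemma \ref{L:visc}, with $j=0$, we have $\cos\Theta\ge\sin\varphi$. Thus \eqref{E:identity} implies
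\[
\int_0^\infty\Big[\sin\varphi\,\rho_s^2+\Big(\tau e^{2\Re\zeta}\sin(\vartheta-\delta_1)-\frac{4\sin^3\varphi}{\sin^2\delta}\Big)\rho^2\Big]ds\le0 .
\]
The parameters $\beta$, $n$ and $\sigma$ have disappeared.

Now choose $\varphi$ so that
\[
\tau=16\,\delta^{-3}e^{-q\delta}\sin^3\varphi .
\]
This is possible because the right side is continuous in $\varphi$, tends to $0$ as $\varphi\to0$, and tends to $\infty$ as $\varphi\to\pi/6$. Set $\xi=2s\sin\varphi$ and divide by $4\sin^3\varphi$. The result is
\begin{equation}\label{E:schr}
\int_0^\infty\Big[\rho_\xi^2+\Big(V(\xi-\delta)-\frac1{\sin^2\delta}\Big)\rho^2\Big]d\xi\le0 ,
\end{equation}
where, with $M=4/\delta^3$,
\[
V(y)=Me^{qy}\sin y\quad(-\delta\le y\le\pi/2),\qquad V(y)\ge Me^{qy}\cos\varphi\quad(y>\pi/2).
\]
The following ground state bound plays the part of the harmonic oscillator bound in \cite{BW,GGN}. It contradicts \eqref{E:schr}, and so completes the proof of Proposition \ref{P:modes}.

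\begin{Lemma}
For each $\varphi\in(0,\pi/6)$, the left side of \eqref{E:schr} is positive for all nonzero $\rho\in H^1_0(0,\infty)$.
\end{Lemma}

\begin{proof}
Suppose first that $\delta\le5/4$. We claim that $V(y)\ge My$. For $y\le0$ this follows from $e^{qy}\sin y\ge\sin y\ge y$. For $0\le y\le\pi/2$, use $e^{qy}\sin y\ge(1+y)(y-y^3/6)\ge y$. For $y>\pi/2$, use $e^{qy}\cos\varphi\ge e^y/2\ge y$.

The lowest Dirichlet eigenvalue of $-\partial_\xi^2+M\xi$ on the half-line is $a_1M^{2/3}$, where $-a_1=-2.338\ldots$ is the first zero of the Airy function. The claim follows in this case from
\[
a_1M^{2/3}-M\delta=\frac{4^{2/3}a_1-4}{\delta^2}>\frac{1.89}{\delta^2}>\frac1{\sin^2\delta},
\]
where we used $(\delta/\sin\delta)^2<1.74$.

Suppose next that $\delta>5/4$. Then $q>9$, $1<M<2.05$ and $1/\sin^2\delta<1.12$. Everywhere we have $V\ge-M/(eq)>-0.09$. For $y\ge0.3$ we have $V\ge e^{2.7}\sin0.3>4$. With $\xi_2=\delta+0.3$, the left side of \eqref{E:schr} is therefore at least
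\[
\int_0^{\xi_2}\big(\rho_\xi^2-1.1^2\rho^2\big)d\xi+\int_{\xi_2}^\infty\big(\rho_\xi^2+\rho^2\big)d\xi\ \ge\ \big(1.1\cot(1.1\,\xi_2)+1\big)\rho(\xi_2)^2 .
\]
Since $1.1\,\xi_2<2.06$, the coefficient on the right exceeds $0.4$. If $\rho(\xi_2)=0$, the left side is still positive unless $\rho=0$, because $1.1\,\xi_2<\pi$.
\end{proof}

\section{Decay via hypocoercivity}\label{S:hypo}

The absence of anomalous modes does not by itself give stability, since the essential spectrum of $\cL$ reaches the origin. In this section we control the resolvent near that point and obtain our main result.

\begin{Theorem}\label{T:cyl}
Let $\alpha$ be any real number. For $1<q\le2$ and $j=0,1$,
\begin{equation}\label{E:semigroup}
\|\nabla^je^{-t\cL}PF\|\le C_{\alpha,q}\,t^{-\frac j2-\frac1q+\frac12}\|F\|_{L^q},\qquad t>0 .
\end{equation}
Moreover, there exist $\varepsilon,C>0$, depending on $\alpha$, with the following property. For every $v_0\in L^2_\sigma(\Omega)$ with $\|v_0\|\le\varepsilon$, equation \eqref{E:pert} has a global mild solution $v\in C([0,\infty);L^2_\sigma)\cap C((0,\infty);X)$ with $v(0)=v_0$. It satisfies
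\[
\|v(t)\|+t^{1/2}\|\nabla v(t)\|\le C\|v_0\|,\qquad \lim_{t\to\infty}\big(\|v(t)\|+t^{1/2}\|\nabla v(t)\|\big)=0 .
\]
\end{Theorem}

On $X$ we use the norms $\|v\|_\lambda^2=\|\nabla v\|^2+|\lambda|\|v\|^2$, and we write $\|\cdot\|_{\lambda,*}$ for the dual norms on $X'$. The theorem rests on one estimate.

\begin{Proposition}\label{P:res}
For $\Re\lambda\ge0$ and $\lambda\ne0$, the operator $\lambda+\cL:X\to X'$ is invertible, and
\begin{equation}\label{E:res}
\|v\|_\lambda\le C_\alpha\|(\lambda+\cL)v\|_{\lambda,*}.
\end{equation}
\end{Proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{T:cyl}]
Since $\|v\|_{\lambda,*}\le|\lambda|^{-1}\|v\|_\lambda$, a Neumann series extends \eqref{E:res} to a sector $|\arg\lambda|\le\pi/2+\varepsilon_0$. The Gagliardo--Nirenberg inequality gives $\|w\|_{L^{q'}}\le C|\lambda|^{-1/q'}\|w\|_\lambda$, where $q'$ is conjugate to $q$. Hence, in that sector,
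\[
\|\nabla^j(\lambda+\cL)^{-1}PF\|\le C|\lambda|^{\frac j2+\frac1q-\frac32}\|F\|_{L^q}.
\]
Integrating $e^{\lambda t}(\lambda+\cL)^{-1}$ along the boundary of the sector, with an arc of radius $1/t$ around the origin, yields \eqref{E:semigroup}.

Let $N_v(t)=\|v(t)\|+t^{1/2}\|\nabla v(t)\|$. We work in the space of $v\in C([0,\infty);L^2_\sigma)\cap C((0,\infty);X)$ such that $t^{1/2}\|\nabla v\|\to0$ as $t\to0$ and $N_v\to0$ as $t\to\infty$, with norm $\sup N_v$. By \eqref{E:semigroup} and the density of compactly supported fields, $e^{-t\cL}v_0$ lies in this space and has norm at most $C\|v_0\|$.

Ladyzhenskaya's inequality gives $\|v\cdot\nabla w\|_{L^{4/3}}\le Ct^{-3/4}N_vN_w$. Therefore
\[
t^{j/2}\Big\|\nabla^j\int_0^te^{-(t-s)\cL}P(v\cdot\nabla w)\,ds\Big\|\le C\int_0^1(1-s)^{-\frac14-\frac j2}s^{-\frac34}N_v(ts)N_w(ts)\,ds .
\]
The same bound holds with $N_w$ replaced by $(ts)^{1/2}\|\nabla w(ts)\|$. By dominated convergence, the bilinear term in Duhamel's formula maps the space boundedly into itself. The contraction principle finishes the proof.
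\end{proof}

It remains to prove Proposition \ref{P:res}. In the next two subsections, $n\ge1$ and $\beta\ne0$ are fixed, $\Re\lambda\ge0$, and $\lambda\ne0$. Constants depend only on $n$ and $\beta$. Functions of $r$ are identified with the corresponding functions of angular frequency $n$, and their norms are taken in $L^2((1,\infty),r\,dr)$. We write
\[
[f,g]=\int_1^\infty\big(f'g'+n^2r^{-2}fg\big)\,r\,dr,\qquad |f|_1^2=[f,\overline f].
\]

\subsection{The functional}

Let $\cP_D$ denote $\cP$ on $H^2$ with the condition $f(1)=0$. It is a compact perturbation of $\lambda-\Delta_n$, and it is injective by the energy identity. Hence it is invertible.

\begin{Lemma}\label{L:hypo}
If $f=\cP_D^{-1}h$, then
\[
\|r^{-2}f\|+\|\Delta_nf\|+|\lambda|^{1/2}|f|_1+|f'(1)|\le C\|h\| .
\]
\end{Lemma}

For $n=1$ and $\beta=0$, the bound on $\|r^{-2}f\|$ fails as $\lambda\to0$. It is the rotation that makes it true.

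\begin{proof}
Write $f=r\,c(\zeta)$ and $H=rh$, with $\zeta=\log r$. In this proof, primes, norms and inner products for functions of $\zeta$ refer to $L^2((0,\infty),d\zeta)$. Then $\|c\|=\|r^{-2}f\|$, $\|H\|=\|h\|$, and
\begin{equation}\label{E:c}
-D+(n^2-1+i\beta+\lambda e^{2\zeta})c=H,\qquad D:=c''+2c',\qquad c(0)=0 .
\end{equation}
Let $a=1/(18+4\beta^2)$ and $b=a\beta$, so that $b^2\le a$. The analogue of the functional in \cite{BW} is
\[
\Phi=\int_0^\infty e^{2\zeta}\big(|c|^2+a|c'|^2+2b\Im(c\overline{c'})\big)d\zeta\ \ge0 .
\]
Integration by parts shows that $\Phi=(e^{2\zeta}c,\cM c)$, where $\cM c=c-aD+2ib(c'+c)$.

We pair \eqref{E:c} with $\cM c$ and take real parts. The term containing $\lambda$ equals $\Phi\Re\lambda\ge0$. Using $(D,c)=-\|c'\|^2+2(c',c)$ and $\Re(c',c)=0$, the other terms satisfy
\begin{align*}
\Re(c,\cM c)&=\|c\|^2+a\|c'\|^2+2b\Im(c,c')\ \ge0,\\
\Re(i\beta c,\cM c)&=2b\beta\|c\|^2+2a\beta\Im(c,c'),\\
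\Re(-D,\cM c)&\ge\|c'\|^2+a\|D\|^2-2|b|\,\|c'\|\big(\|D\|+2\|c\|\big).
\end{align*}
The positive term $2b\beta\|c\|^2$ comes from the commutator of the cross term with the advection. By Young's inequality,
\[
6a|\beta|\|c\|\|c'\|\le a\beta^2\|c\|^2+9a\|c'\|^2,\qquad 2a|\beta|\|D\|\|c'\|\le\tfrac a2\|D\|^2+2a\beta^2\|c'\|^2 .
\]
Since $9a+2a\beta^2=1/2$, we arrive at
\[
a\beta^2\|c\|^2+\tfrac12\|c'\|^2+\tfrac a2\|D\|^2\le\|H\|\,\|\cM c\| .
\]
Thus $\|c\|+\|c'\|+\|c''\|\le C\|H\|$. This bounds $\|r^{-2}f\|$, $\|\Delta_nf\|$ and the boundary derivative $c'(0)$. The equation then gives $|\lambda|\|f\|\le C\|h\|$, and finally $|f|_1^2\le\|f\|\|\Delta_nf\|$.
\end{proof}

\subsection{The no-slip condition}

Fix a smooth function $\eta$ with $\eta(r)=1$ for $r\le1$ and $\eta(r)=0$ for $r\ge2$. Let $R=|\lambda|^{-1/2}$ and $\eta_R(r)=\eta(r/R)$.

\begin{Lemma}\label{L:noslip}
If $|\lambda|$ is small enough, then for every $h\in L^2$ there are a function $f$ and a constant $\gamma$ such that
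\[
\cP f=h+\gamma r^{-n},\qquad f(1)=f'(1)=0,\qquad f-\gamma\lambda^{-1}r^{-n}\in H^2,
\]
and $\|\Delta_nf\|+|\lambda|^{1/2}|f|_1\le C\|h\|$.
\end{Lemma}

\begin{proof}
We first find $f_*$ with
\[
\cP f_*=r^{-n},\qquad f_*(1)=0,\qquad f_*-\lambda^{-1}r^{-n}\in H^2,\qquad \|\Delta_nf_*\|+|\lambda|^{1/2}|f_*|_1\le C .
\]
For $n\ge2$ we take $f_*=\cP_D^{-1}r^{-n}$. For $n=1$ the source is not in $L^2$, so we start from
\[
f_0=(1-\eta)\,\eta_R\,\frac r{i\beta}+(1-\eta_R)\frac1{\lambda r},\qquad R\ge2 .
\]
The error $\cP f_0-1/r$ is $O(1)$ for $r<2$, equals $\lambda r/(i\beta)$ for $2<r<R$, is $O(1/R)$ for $R<r<2R$, and equals $i\beta/(\lambda r^3)$ for $r>2R$. Its norm is therefore bounded. In the same way, $\|\Delta_1f_0\|\le C$ and $|f_0|_1\le CR$. By Lemma \ref{L:hypo}, $f_*=f_0-\cP_D^{-1}(\cP f_0-1/r)$ has the required properties.

The injectivity of $\cP_D$ shows that $K_\mu(\sqrt\lambda)\neq0$. Green's formula gives
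\[
f_*'(1)=\int_1^\infty\frac{K_\mu(\sqrt\lambda\,r)}{K_\mu(\sqrt\lambda)}\,r^{1-n}\,dr .
\]
In the sector $|\arg z|\le\pi/4$ we have $|K_\mu(z)|\le C|z|^{-\Re\mu}$, and $z^\mu K_\mu(z)\to2^{\mu-1}\Gamma(\mu)$ as $z\to0$. Also $\Re\mu>n$, because $\beta\ne0$. By dominated convergence, $f_*'(1)\to1/(\mu+n-2)\neq0$ as $\lambda\to0$.

Now put $f_h=\cP_D^{-1}h$, $\gamma=-f_h'(1)/f_*'(1)$ and $f=f_h+\gamma f_*$. The bounds follow from Lemma \ref{L:hypo}.
\end{proof}

\subsection{Proof of Proposition \ref{P:res}}

Let $B(v,w)=\int_\Omega(\curl v)\,U^\perp\cdot\overline w$. Since $\|\curl v\|=\|\nabla v\|$ on $X$, we have $|B(v,w)|\le\|\nabla v\|\|w/r\|$. The map $w\mapsto w/r$ is compact from $X$ to $L^2$, so $\lambda+\cL$ is a compact perturbation of the isomorphism $\lambda+A$. It is injective by \S\ref{S:modes}. Hence it is invertible, and \eqref{E:res} holds uniformly on compact subsets of $\{\Re\lambda\ge0\}\setminus\{0\}$.

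Next, note that
\[
\big|\lambda\|v\|^2+\|\nabla v\|^2\big|\ge\|v\|_\lambda^2/\sqrt2 .
\]
Thus \eqref{E:res} follows from the energy identity whenever $|\alpha B(v,v)|\le\frac12\|v\|_\lambda^2$. This is the case if $\alpha=0$ or $|\lambda|\ge\alpha^2$, and it is also the case for the angular mode $n=0$. It holds as well for modes with $|n|\ge1+2|\alpha|$. Indeed, the Cartesian components of such a mode have frequencies $n\pm1$, so $\|v/r\|\le\|\nabla v\|/(|n|-1)$.

The angular modes are orthogonal for all the norms involved. It therefore suffices to treat one fixed $n\ge1$, with $\beta\ne0$ and $|\lambda|$ small.

Let $v=\nabla^\perp(\psi e^{in\theta})$, $\omega=\Delta_n\psi$ and $N=\|(\lambda+\cL)v\|_{\lambda,*}$. Testing with $\nabla^\perp(\overline fe^{in\theta})\in X$, where $f(1)=f'(1)=0$, gives
\begin{equation}\label{E:weak}
\Big|\lambda[\psi,f]+\int_1^\infty\omega\,(\Delta_nf-i\beta r^{-2}f)\,r\,dr\Big|\le CN\big(\|\Delta_nf\|+|\lambda|^{1/2}|f|_1\big).
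\end{equation}
Because $\psi(1)=\psi'(1)=0$, we have $[\psi,r^{-n}]=0$, and $[\psi,g]=-\int\omega g\,r\,dr$ for all $g\in H^1$.

Take $f$ from Lemma \ref{L:noslip} with $h=\overline\omega$, and apply these identities with $g=f-\gamma\lambda^{-1}r^{-n}$. The left side of \eqref{E:weak} becomes
\[
\Big|\int_1^\infty\omega\,(\cP f-\gamma r^{-n})\,r\,dr\Big|=\|\omega\|^2 .
\]
Consequently $\|\omega\|\le CN$.

To bound $v$ itself, write $|\psi|_1^2=[\psi,\eta_R\overline\psi]+[\psi,f]$, where now $f=(1-\eta_R)\overline\psi$. The first term is at most $\|\omega\|\|\eta_R\psi\|\le2R\|\omega\||\psi|_1$. For the second we use \eqref{E:weak}, together with
\[
|f|_1\le C|\psi|_1,\qquad \|\Delta_nf\|+\|r^{-2}f\|\le C\big(\|\omega\|+|\psi|_1/R\big).
\]
The result is
\[
|\lambda||\psi|_1^2\le C(\|\omega\|+N)\big(\|\omega\|+|\lambda|^{1/2}|\psi|_1\big).
\]
Hence $|\lambda|^{1/2}|\psi|_1\le CN$, and \eqref{E:res} is proved. \qed

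\section{Pipe flow}\label{S:pipe}

In this section $r$ is the distance to the axis of a pipe of radius one, and $z$ is the axial coordinate. In viscous units, Poiseuille flow is $\alpha(1-r^2)e_z$, with Reynolds number $\alpha>0$.

\begin{Theorem}\label{T:pipe}
Let $\alpha>0$ and $k\in\mathbb R$. Suppose that the Navier--Stokes equation, linearized about Poiseuille flow with the no-slip condition, has a nonzero axisymmetric solution $e^{\lambda t+ikz}v(r)$. Then $\Re\lambda<0$.
\end{Theorem}

\subsection{Reduction to the system \eqref{E:system}}

Assume that $\Re\lambda\ge0$. The swirl component satisfies a closed advection--diffusion equation with a Dirichlet condition, so it vanishes. If $k=0$, then $v_r=0$ and $v_z$ solves the heat equation, so $v=0$. By conjugation we may thus take $k>0$.

Put $\beta=\alpha k$ and $\Lambda=\overline\lambda-i\beta$, and let $g$ be $r^{1/2}$ times the conjugate of the azimuthal vorticity. Then $g\not\equiv0$, the function $r^{-3/2}g$ is entire, and
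\[
g''=\Big(k^2+\frac3{4r^2}+\Lambda+i\beta r^2\Big)g .
\]
The function $h=r^{1/2}I_1(kr)$ solves $h''=(k^2+3/(4r^2))h$. As in \S\ref{S:modes}, the two boundary conditions on the stream function give $\int_0^1hg\,dr=0$. Define
\[
W=\int_0^rhg\,dr',\qquad Z=r^{-2}\int_0^rr'W\,dr',\qquad \zeta=-\log r .
\]
Since $W_{rr}-2(h'/h)W_r=hg'-h'g$ has derivative $(\Lambda+i\beta r^2)W_r$, we obtain \eqref{E:system} with
\[
\cD=r^{-2}\big(-\partial_r^2+2(h'/h)\partial_r\big).
\]

We now set $W=rI_1(kr)u$ and $m=E^2|r/I_1(kr)|^2$. Let $j_l$ be the positive zeros of $J_1$. Using the product formula for $I_1$, we find
\begin{gather*}
m(\cD W)\overline W=e^{2i\vartheta}E^2\big(-u_{\zeta\zeta}+(4+k^2r^2Q)u\big)\overline u,\qquad m|W|^2=|r|^4\rho^2,\\
Q=1-4\sum_l\frac{j_l^2-k^2r^2}{(j_l^2+k^2r^2)^2},\qquad
\frac{m_s}{2m}=\kappa+\Re\sum_l\frac{2e^{i\varphi_1}k^2r^2}{j_l^2+k^2r^2}.
\end{gather*}
Our contours will satisfy $0\le\vartheta<\pi/2$. Since $\arg r^2=-\vartheta$, it follows that $m_s\ge2\kappa m$. Moreover $|Q-1|\le4\sum j_l^{-2}=1/2$, so $|\arg Q|\le\pi/6$.

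For $\tau\le0$, the choice $\varphi=0$, $\chi=\pi/2$, $\kappa=0$ gives a contradiction exactly as before.

For $\tau>0$, we use \eqref{E:family} on the tilted leg, with $0<\delta\le\pi/12$. Thus $25^\circ\le\varphi<30^\circ$ and $30^\circ<\chi\le40^\circ$. This time we place the corner at $\vartheta=\chi$ and take $\kappa=1$ on the horizontal leg. There $u=O(e^{-2s})$, so all the integrals converge.

Lemma \ref{L:shear} gives $T_{\rm shear}\ge0$. The terms containing $\sigma$ and $Q$ are nonnegative, because $|\vartheta-\delta_1|\le\pi/6$. We apply Lemma \ref{L:visc} with $j=2$.

On the horizontal leg, $\Theta=\chi$ and the term containing $\tau$ vanishes. That leg contributes at least
\[
\int_{s_1}^\infty\Big[\cos\chi\,\rho_s^2+\Big(4\cos\chi-\frac1{\cos\chi}\Big)\rho^2\Big]ds\ \ge\ \sqrt{4\cos^2\chi-1}\;\rho(s_1)^2\ \ge\ \rho(s_1)^2 .
\]
The left side is positive, and the corner term has size $2\sin\varphi\sin\delta\,\rho(s_1)^2\le0.3\,\rho(s_1)^2$. So these two contributions have a positive sum.

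On the tilted leg, $\cos\Theta=\sin(2\vartheta+\varphi)$. Use $\vartheta=2s\sin\varphi$ as the variable and divide by $4\sin^3\varphi$. This leg then contributes at least a positive multiple of
\[
\mathcal E=\int_0^\chi\Big[G\rho_\vartheta^2+\Big(\frac{\cos(2\vartheta-\delta)}{\sin^3\varphi}-\frac1{G\sin^2\delta}+Me^{-q\vartheta}\sin(\vartheta-\delta)\Big)\rho^2\Big]d\vartheta ,
\]
where
\[
G=\frac{\sin(2\vartheta+\varphi)}{\sin\varphi}=\cos2\vartheta+q\sin2\vartheta\ge1,\qquad M=\frac\tau{4\sin^3\varphi}.
\]
The next lemma therefore contradicts \eqref{E:identity} and proves Theorem \ref{T:pipe}.

\subsection{The ground state bound}

\begin{Lemma}
For each $\tau>0$ there is $\delta\in(0,\pi/12]$ such that $\mathcal E\ge0$ whenever $\rho(0)=0$.
\end{Lemma}

\begin{proof}
We first show that $\mathcal E\ge0$ if $M=2.2/\delta^3$, for any $\delta\in(0,\pi/12]$. Discard the positive term containing $\cos(2\vartheta-\delta)$. The remaining potential is $e^{-q\vartheta}S$, where
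\[
S=M\sin(\vartheta-\delta)-\frac1{G_1\sin^2\delta},\qquad G_1=e^{-q\vartheta}G .
\]
The function $G_1$ is log-concave in $\vartheta$ and in $q$ separately. At the corners of the rectangle $0\le\vartheta\le\pi/8$, $\sqrt3\le q\le2.15$, its values are $1$, $0.978\ldots$ and $0.957\ldots$. Hence $G_1\ge0.95$ for $\vartheta\le L:=3\delta/2$. Also $1/\sin^2\delta\le1.03/\delta^2$. For $\vartheta\le L$ we deduce
\[
S\ge M(\vartheta-\delta)-\frac{M\delta^3}{48}-\frac{1.085}{\delta^2}\ge-M(L-\vartheta).
\]
In particular $S(L)\ge0$. At the other endpoint,
\[
MG_1(\chi)\sin(\chi-\delta)=Me^{-q\chi}\cos\delta>0.21M>\frac1{\sin^2\delta},
\]
so $S(\chi)\ge0$. Since $G_1\sin(\vartheta-\delta)$ is log-concave on $[L,\chi]$, we have $S\ge0$ on that whole interval. Consequently
\[
\mathcal E\ge\int_0^L\big(\rho_\vartheta^2-M(L-\vartheta)\rho^2\big)d\vartheta .
\]
Let $y=1-\vartheta/L$ and $f=(1-y^3)(1-y^3/4)$. Then $f>0$ on $(0,L]$, $f_\vartheta(L)=0$, and $-f_{yy}=7.5\,y(1-y^3)\ge7.5\,yf$. Since $ML^3=7.425<7.5$, the function $f$ is a positive supersolution, and the last integral is nonnegative.

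As $\delta$ decreases from $\pi/12$ to $0$, the corresponding value $\tau=8.8\,\delta^{-3}\sin^3\varphi$ varies continuously from some $\tau_0$ to $\infty$. This settles the case $\tau\ge\tau_0$.

For $\tau<\tau_0$ we take $\delta=\pi/12$. The form $\mathcal E$ is affine in $M$, so it is enough to check $M=0$. The potential is then concave in $\vartheta$, and its values at $0$ and $\chi$ are $-2.13\ldots$ and $-0.93\ldots$. On the other hand, $\int_0^\chi\rho_\vartheta^2\ge(\pi/2\chi)^2\int_0^\chi\rho^2$, and $(\pi/2\chi)^2=81/16$. Hence $\mathcal E\ge0$.
\end{proof}

\section{Discussion} \label{S:disc}

We have shown that the flow around a rotating cylinder attracts small planar perturbations of finite energy at every Reynolds number. At large distances, the cross term between a function and its derivative gave the weighted estimate that replaces Hardy's inequality. At the wall, a tilted contour reduced a non-self-adjoint problem in four real parameters to a one-parameter family of ground state bounds.

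Several questions remain. We have not tracked how $\varepsilon$ in Theorem \ref{T:cyl} depends on $\alpha$, and we say nothing about large perturbations or three-dimensional ones. Our proof also uses the fact that there is only one wall, since the primitive of the vorticity is taken from infinity or from the axis. It therefore does not cover Couette flow between two cylinders.

Finally, for non-axisymmetric perturbations of pipe flow, the azimuthal vorticity no longer satisfies a closed equation. Linear stability at all Reynolds numbers in that case is not settled by our method, and would require an analogue of \eqref{E:system} for the coupled equations.

\end{document}
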